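\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\K}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Tup}{\operatorname{Tup}}
\newcommand{\atp}{\operatorname{atp}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}

\title{Amalgamation spectra and measurable cardinals}
\author{Claude}
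\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper studies the cardinals in which an abstract elementary class can have the amalgamation property. Grossberg conjectured that amalgamation has a Hanf number. We show that the conjecture is equivalent to the existence of a proper class of measurable cardinals. More precisely, the Hanf number for classes with L\"owenheim--Skolem number at most $\kappa$ exists if and only if there is a measurable cardinal above $\kappa$, and it is never smaller than the first such cardinal.

The main tool is a construction of universal classes in which the obstruction to amalgamation is an abelian group of twists. We finish with examples, among them a sentence of $L_{\omega_1,\omega}$ which, if $V=L$, fails amalgamation in exactly the successor cardinals.
\end{abstract}

\maketitle

\section*{Introduction}

Much of the classification theory of abstract elementary classes (AECs) assumes the amalgamation property, so one would like to know whether amalgamation in one large cardinal guarantees it in all larger ones. Grossberg \cite[Conjecture~9.3]{Gr} conjectured that it does. In the form studied in \cite{KL}, the conjecture says that for every $\kappa$ there is a cardinal $\mu$ such that any AEC with L\"owenheim--Skolem number at most $\kappa$ that has amalgamation in $\mu$ has amalgamation in every $\lambda\ge\mu$. The least such $\mu$ is the \emph{Hanf number for amalgamation}, and we denote it by $H(\kappa)$.

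Lower bounds were first studied by Baldwin, Kolesnikov, and Shelah \cite{BKS}. Kolesnikov and Lambie-Hanson \cite{KL} then showed that the Hanf number for the family of coloring classes is $\beth_{\kappa^+}$. Baldwin, Koerwien, and Laskowski \cite{BKL} found classes whose amalgamation spectrum, which lies below $\aleph_\omega$, is not an interval. In the other direction, Baldwin and Boney \cite{BB} showed that amalgamation transfers upward from a strongly compact cardinal above $\kappa$ (see also \cite{LR}), and asked whether this bound is optimal. The closest result to ours is due to Boney and Souldatos \cite{BoSo}, who constructed a class in which \emph{joint embedding} both holds and fails cofinally often below the first measurable cardinal. For amalgamation, as far as we know, it has remained open whether the conjecture is a theorem of ZFC, and even whether $\beth_{(2^\kappa)^+}$ is a bound.

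We prove that $H(\kappa)$ exists if and only if there is a measurable cardinal above $\kappa$, and that it is then at least the first such cardinal (Theorem~\ref{main}). Thus Grossberg's conjecture is equivalent to a large cardinal axiom, and it is false in $L$. The counterexamples are universal classes, axiomatized by sentences of $L_{\kappa^+,\omega}$, that have joint embedding and no maximal models.

The method has a parallel in the work of Goodrick, Kim, and Kolesnikov \cite{GKK} on first-order theories, where cardinality plays no role. They measure the ways of twisting a side of an amalgamation diagram by an abelian group, which arises from connected groupoids, and they obtain a problem with no solution from a solvable one by twisting a single side. We use a loose form of this last idea, though none of their theorems. Twists of double covers also underlie the earlier infinitary examples of Hart and Shelah \cite{HS}.

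Since the construction in Section~2 is the heart of the paper, let us describe it informally. A model consists of a structure $A$ and a tree, which may be empty. Picture a two-element fiber above each finite tuple from $A$. Every vertex of the tree selects a point in each fiber, so two vertices differ by a twist, that is, a $\Z/2\Z$-valued function on tuples. Every edge carries a description of a would-be embedding of $A$ into a member of a fixed class $\cB$, and the description has to be correct wherever the two ends of the edge disagree.

If the base of an amalgamation problem contains a vertex, then the two trees are already connected to each other and there is no obstruction. If it does not, we may add one vertex on each side and twist one of the two in every fiber. A solution must join these vertices by a finite path, and some edge on the path then describes an actual embedding of $A$. We allow the tree to be empty only when $A$ belongs to a second fixed class $\cA$. The result is a class that has amalgamation in $\lambda$ exactly when every member of $\cA$ of size $\lambda$ embeds into a member of $\cB$ (Theorem~\ref{transfer}).

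In Section~3, we observe that from a measurable cardinal on, a failure of amalgamation persists in all larger cardinals. This is enough for the Hanf number to exist. In Section~4, we show that below the first measurable cardinal the failures can be prescribed by an arbitrary second-order sentence (Theorem~\ref{spectrum}), and we deduce the main theorem. Section~5 contains examples. One of them shows that $H(\aleph_0)$ can be strictly larger than the first measurable cardinal, although the two can also be equal.

\section{The basic notions: amalgamation and embeddability}

We begin with conventions. We work in ZFC and refer to \cite{Ba} for the definition of an AEC $(\K,\preceq)$. As usual, the L\"owenheim--Skolem number $\LS(\K)$ is infinite and at least the size of the vocabulary. The letters $\kappa$, $\lambda$, $\mu$, and $\theta$ denote infinite cardinals.

\begin{definition}
An \emph{amalgamation problem} in $\K$ is a pair of $\K$-embeddings $f_\ell:M_0\to M_\ell$, $\ell=1,2$. A \emph{solution} is a pair of $\K$-embeddings $g_\ell:M_\ell\to N$ with $g_1f_1=g_2f_2$. It is \emph{disjoint} if $g_1(M_1)\cap g_2(M_2)=g_1f_1(M_0)$.

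The problem has \emph{size $\lambda$} if $M_0$, $M_1$, and $M_2$ all have cardinality $\lambda$. The class has \emph{(disjoint) amalgamation in $\lambda$} if every problem of size $\lambda$ has a (disjoint) solution.
\end{definition}

\begin{definition}
A cardinal $\mu\ge\kappa$ is a \emph{Hanf bound for $\kappa$} if every AEC $\K$ with $\LS(\K)\le\kappa$ that has amalgamation in $\mu$ has amalgamation in every $\lambda\ge\mu$. The least Hanf bound, if there is one, is $H(\kappa)$.
\end{definition}

\begin{notation}
We write $\m(\kappa)$ for the least measurable cardinal greater than $\kappa$. If there is none, then $\m(\kappa)=\infty$, and every cardinal is smaller than $\m(\kappa)$.
\end{notation}

The classes that we construct have finitary vocabularies with no symbols of arity zero, and it is convenient to admit the empty structure. For a structure $A$, let $\Tup(A)$ be the set of non-empty finite tuples from $A$. For $\bar a\in\Tup(A)$ of length $n$, let $\gen{\bar a}$ be the substructure generated by $\bar a$, and let $\atp_A(\bar a)$ be the set of atomic formulas in $z_1,\dots,z_n$ that are true of $\bar a$.

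\begin{definition}
An isomorphism-closed class $\cA$ of $\tau$-structures is \emph{universal} if, for every $\tau$-structure $A$, we have $A\in\cA$ if and only if $\gen{\bar a}\in\cA$ for all $\bar a\in\Tup(A)$.

It is \emph{$\kappa$-axiomatizable} if $|\tau|\le\kappa$ and $\cA$ is the class of models of at most $\kappa$ sentences $\forall\bar x\,\psi(\bar x)$, where each $\psi$ is a quantifier-free formula of $L_{\kappa^+,\omega}$.
\end{definition}

A universal class is closed under substructures and under direct limits of embeddings. Ordered by the substructure relation, it is an AEC with L\"owenheim--Skolem number $|\tau|+\aleph_0$.

\begin{definition}
An \emph{embedding pair} $(\cA,\cB)$ consists of a universal class $\cA$ in a vocabulary $\tau$ and a universal class $\cB$ in a vocabulary $\tau'\supseteq\tau$. A $\tau$-structure is \emph{embeddable} if it embeds into the $\tau$-reduct of a member of $\cB$.
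\end{definition}

\section{Twists and the failure of amalgamation}

The goal of this section is to convert a question about embeddability into a question about amalgamation in the same cardinal. Throughout the section, $(\cA,\cB)$ is a fixed embedding pair with vocabularies $\tau\subseteq\tau'$. We do not assume that either class has any amalgamation.

\subsection{The group of twists}

\begin{definition}
Let $A$ be a $\tau$-structure. A \emph{chart} on $A$ is a function $t$ that assigns to each $\bar a\in\Tup(A)$, of length $n$ say, a set $t(\bar a)$ of atomic $\tau'$-formulas in $z_1,\dots,z_n$.

The chart is \emph{correct at $\bar a$} if there are $B\in\cB$ and a $\tau$-embedding $h:\gen{\bar a}\to B$ such that $t(\bar c)=\atp_B(h(\bar c))$ for every tuple $\bar c$ whose entries are among the entries of $\bar a$.
\end{definition}

\begin{remark}\label{local}
Correctness at $\bar a$ depends only on $\gen{\bar a}$ and on the values of $t$ at tuples made of entries of $\bar a$. It implies correctness at each of those tuples.
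\end{remark}

\begin{definition}
A \emph{twist} of $A$ is a function $g:\Tup(A)\to\Z/2\Z$. It is \emph{admissible} if there is a chart on $A$ that is correct at every $\bar a$ with $g(\bar a)=1$.

Let $\Gamma(A)$ be the abelian group of all twists modulo the subgroup generated by the admissible ones. We write $\one$ for the twist with constant value $1$.
\end{definition}

\begin{lemma}\label{group}
For a non-empty $\tau$-structure $A$, the following are equivalent:
\begin{enumerate}
\item $A$ is embeddable;
\item some chart on $A$ is correct at every tuple;
\item $\Gamma(A)=0$;
\item the class of $\one$ in $\Gamma(A)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) $\Rightarrow$ (2): Given an embedding $h:A\to B\in\cB$, let $t(\bar a)=\atp_B(h(\bar a))$.

(2) $\Rightarrow$ (3) holds because every twist is then admissible, and (3) $\Rightarrow$ (4) is trivial.

(4) $\Rightarrow$ (2): Write $\one=g_1+\dots+g_k$, where the chart $t_i$ witnesses that $g_i$ is admissible. Suppose that each $t_i$ is incorrect at some tuple $\bar a_i$, and let $\bar a$ be the concatenation of $\bar a_1,\dots,\bar a_k$. By Remark~\ref{local}, no $t_i$ is correct at $\bar a$. So $g_i(\bar a)=0$ for all $i$, a contradiction.

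(2) $\Rightarrow$ (1): For each finite non-empty $F\subseteq A$, let $h_F:\gen{F}\to B_F$ witness correctness at an enumeration of $F$. Passing to a substructure, we may assume that $h_F(F)$ generates $B_F$. If $F\subseteq G$ and $\bar a$ enumerates $F$, then $h_F(\bar a)$ and $h_G(\bar a)$ both have the atomic type $t(\bar a)$. So there is a unique $\tau'$-embedding $B_F\to B_G$ taking $h_F(\bar a)$ to $h_G(\bar a)$.

By uniqueness these embeddings form a directed system, and its limit $B$ is in $\cB$. Send $a\in A$ to the image in $B$ of $h_F(a)$, for any $F$ containing $a$. This map preserves the atomic $\tau$-type of every finite tuple, so it is a $\tau$-embedding.
\end{proof}

\subsection{The class associated with an embedding pair}

By a \emph{tree} we mean a graph that has no cycles and in which any two vertices are joined by a finite path. The empty graph is a tree.

\begin{definition}\label{class}
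A member $M$ of the class $\K(\cA,\cB)$ is the disjoint union of a set $P$ of \emph{points} and a set $T$ of \emph{vertices}, with the following data:
\begin{enumerate}
\item[(a)] an arbitrary $\tau$-structure on $P$;
\item[(b)] a tree with vertex set $T$, together with the function $s:T^2\to T$ such that $s(u,u)=u$ and, for $u\ne v$, $s(u,v)$ is the neighbor of $u$ on the path to $v$;
\item[(c)] a twist $q_v$ of $P$ for each vertex $v$;
\item[(d)] a chart $t_e$ on $P$ for each edge $e$;
\item[(e)] a function $w:\Tup(P)\to M$.
\end{enumerate}
The data are subject to two axioms, in which $\bar a$ ranges over $\Tup(P)$ and $\gen{\bar a}$ is computed in the $\tau$-structure $P$:
\begin{enumerate}
\item[(I)] if $e=\{u,v\}$ is an edge and $q_u(\bar a)\ne q_v(\bar a)$, then $t_e$ is correct at $\bar a$;
\item[(II)] if $\gen{\bar a}\notin\cA$, then $w(\bar a)\in T$.
\end{enumerate}
\end{definition}

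We view $M$ as a one-sorted structure. Its vocabulary contains $\tau$, predicates for $P$ and $T$, the edge relation, and $s$. For each $n\ge1$ it also contains an $n$-ary function for $w$, a relation $Q_n(v,\bar a)$ expressing $q_v(\bar a)=1$, and, for each atomic $\tau'$-formula $\eta$ in $z_1,\dots,z_n$, a relation $R_{n,\eta}(u,v,\bar a)$ expressing that $\{u,v\}$ is an edge and $\eta\in t_{\{u,v\}}(\bar a)$. Outside their intended domains, relations are false and functions return their first argument. The vocabulary has size $|\tau'|+\aleph_0$.

\begin{lemma}\label{universal}
The class $\K(\cA,\cB)$ is universal. If $\cA$ and $\cB$ are $\kappa$-axiomatizable, then so is $\K(\cA,\cB)$.
\end{lemma}

\begin{proof}
The conventions on domains and the symmetry of the relations $R_{n,\eta}$ in $u,v$ are universal first-order conditions. Clause (b) is equivalent to the following: $T$ is a graph with no cycles; $s(u,u)=u$; $s(u,v)$ is adjacent to $u$ when $u\ne v$; and for all $u,v\in T$ some iterate of $x\mapsto s(x,v)$ takes $u$ to $v$. Indeed, the iteration cannot repeat a vertex before it reaches $v$, so it follows the path from $u$ to $v$. These conditions are universal sentences of $L_{\omega_1,\omega}$. By Remark~\ref{local}, an instance of (I) or (II) has the same truth value in $M$ as in any substructure containing its parameters. So the class is universal.

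Now suppose that $\cA$ and $\cB$ are $\kappa$-axiomatizable. The condition $\gen{\bar a}\in\cA$ is the conjunction of all instances of the axioms of $\cA$ at terms in $\bar a$, so (II) has the required form. For (I), put $p=t_e(\bar a)$, where $\bar a=(a_1,\dots,a_n)$. Then $t_e$ is correct at $\bar a$ if and only if:
\begin{enumerate}
\item $p$ is closed under the axioms of equality, so that the $\tau'$-terms in $\bar z$, modulo the equations in $p$, form a structure $B_p$ in which $\bar z$ has atomic type $p$;
\item every instance of an axiom of $\cB$ at terms in $\bar z$ holds in $B_p$;
\item an atomic $\tau$-formula is in $p$ exactly when it is true of $\bar a$;
\item for all $i_1,\dots,i_k\le n$ and all atomic $\eta$, we have $\eta(z_1,\dots,z_k)\in t_e(a_{i_1},\dots,a_{i_k})$ exactly when $\eta(z_{i_1},\dots,z_{i_k})\in p$.
\end{enumerate}
The statement $\eta\in p$ is the atomic formula $R_{n,\eta}(u,v,\bar a)$. Hence each of (1)--(4) is a conjunction of at most $\kappa$ quantifier-free formulas of $L_{\kappa^+,\omega}$.
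\end{proof}

\begin{remark}\label{vertex-free}
If $M\in\K(\cA,\cB)$ has no vertices, then $P^M\in\cA$ by (II). Conversely, each $A\in\cA$ is the structure of points of such an $M$: let $w$ return the first entry of each tuple.

If $M$ has no vertices and $g$ is any twist of $P^M$, we can add a single vertex $v$ with $q_v=g$. There are no edges, so the result is an extension of $M$ in $\K(\cA,\cB)$. We denote it by $M[g]$.
\end{remark}

\subsection{Amalgamation bases}

We now determine the models over which every problem can be solved. First we twist one side.

\begin{proposition}\label{failure}
Suppose that $M\in\K(\cA,\cB)$ has no vertices and that $A=P^M$ is not embeddable. Then the problem given by the inclusions of $M$ into $M[0]$ and $M[\one]$ has no solution.
\end{proposition}

\begin{proof}
The empty structure is embeddable, so $A$ is non-empty. Suppose that there is a solution $N$. We may assume that $M\subseteq N$ and that both embeddings fix $M$. Then $N$ has vertices $u$ and $v$ such that $q_u$ and $q_v$ restrict to $0$ and $\one$ on $\Tup(A)$. Let $u=u_0,u_1,\dots,u_k=v$ be the path between them, and put
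$$
g_i=(q_{u_{i-1}}+q_{u_i})\restriction\Tup(A),\qquad 1\le i\le k.
$$
By (I) and Remark~\ref{local}, the chart of the edge $\{u_{i-1},u_i\}$, restricted to $\Tup(A)$, witnesses that $g_i$ is admissible. Since $g_1+\dots+g_k=\one$, the class of $\one$ in $\Gamma(A)$ is zero. This contradicts Lemma~\ref{group}.
\end{proof}

\begin{proposition}\label{success}
Suppose that $M_0\in\K(\cA,\cB)$, and that either $M_0$ has a vertex or $P^{M_0}$ is embeddable. Then every amalgamation problem with base $M_0$ has a disjoint solution.
\end{proposition}

\begin{proof}
We may assume that the maps $M_0\to M_\ell$ are inclusions and that $M_1\cap M_2=M_0$. Write $P_\ell$ and $T_\ell$ for the points and vertices of $M_\ell$. By Remark~\ref{vertex-free}, we may enlarge $M_1$ and $M_2$ so that $T_1$ and $T_2$ are non-empty. We define a structure $N$ on the set $M_1\cup M_2$. Below, $\ell$ ranges over $\{1,2\}$.

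Let $P=P_1\cup P_2$, and call a tuple from $P$ \emph{mixed} if it lies in neither $\Tup(P_1)$ nor $\Tup(P_2)$. Give $P$ any $\tau$-structure extending $P_1$ and $P_2$. Let $w$ extend the functions of $M_1$ and $M_2$ and send all mixed tuples to some fixed vertex. This ensures (II).

Next we make $T=T_1\cup T_2$ into a tree, and define maps $r_\ell:T\to T_\ell$ that are the identity on $T_\ell$.

If $T_0\ne\emptyset$, take the edges of $T_1$ and $T_2$ and no others. This is a tree, because $T_0$ is a non-empty subtree of both. Let $r_\ell$ send each vertex of $T_{3-\ell}$ to the nearest vertex of $T_0$.

If $T_0=\emptyset$, choose $v_\ell\in T_\ell$ and take the edges of $T_1$ and $T_2$ together with one new edge $e^*=\{v_1,v_2\}$. Let $r_\ell$ send all of $T_{3-\ell}$ to $v_\ell$. In this case $P_0$ is embeddable, so we can also fix a chart $t^*$ on $P_0$ that is correct at every tuple.

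In both cases $T_\ell$ is a subtree of $T$, so the function $s$ of $T$ extends that of $T_\ell$. Moreover,
\begin{equation}\label{collapse}
\text{if $\{u,v\}$ is an edge of $T$ and $r_\ell(u)\ne r_\ell(v)$, then it is an edge of $T_\ell$.}
\end{equation}

For $v\in T$ and $\bar a\in\Tup(P)$, define
$$
q_v(\bar a)=
\begin{cases}
q^{M_\ell}_v(\bar a) & \text{if $\bar a\in\Tup(P_0)$ and $v\in T_\ell$,}\\
q^{M_\ell}_{r_\ell(v)}(\bar a) & \text{if $\bar a\in\Tup(P_\ell)\setminus\Tup(P_0)$,}\\
0 & \text{if $\bar a$ is mixed.}
\end{cases}
$$
For an edge $e$ of $T$, define
$$
t_e(\bar a)=
\begin{cases}
t^{M_\ell}_e(\bar a) & \text{if $e$ is an edge of $T_\ell$ and $\bar a\in\Tup(P_\ell)$,}\\
t^*(\bar a) & \text{if $e=e^*$ and $\bar a\in\Tup(P_0)$,}\\
\emptyset & \text{otherwise.}
\end{cases}
$$
When a clause applies for both values of $\ell$, all its parameters lie in $M_0$, so the two values agree. By construction, $M_1$ and $M_2$ are substructures of $N$.

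It remains to check (I). Let $e=\{u,v\}$ be an edge with $q_u(\bar a)\ne q_v(\bar a)$. Then $\bar a$ is not mixed. If $\bar a\in\Tup(P_0)$, then either $e$ is an edge of some $T_\ell$, and we apply (I) in $M_\ell$, or $e=e^*$, and we use the choice of $t^*$. If $\bar a\in\Tup(P_\ell)\setminus\Tup(P_0)$, then $r_\ell(u)\ne r_\ell(v)$. So $e$ is an edge of $T_\ell$ by \eqref{collapse}, and again we apply (I) in $M_\ell$. In each case, Remark~\ref{local} shows that $t_e$ is correct at $\bar a$ in $N$.
\end{proof}

\begin{theorem}\label{transfer}
The universal class $\K(\cA,\cB)$ has joint embedding and no maximal models. For every infinite cardinal $\lambda$, the following are equivalent:
\begin{enumerate}
\item $\K(\cA,\cB)$ has amalgamation in $\lambda$;
\item $\K(\cA,\cB)$ has disjoint amalgamation in $\lambda$;
\item every member of $\cA$ of cardinality $\lambda$ is embeddable.
\end{enumerate}
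\end{theorem}

\begin{proof}
Proposition~\ref{success}, applied over the empty structure, shows that any two members embed disjointly into a third. The class has a non-empty member by Remark~\ref{vertex-free}, so the first sentence follows.

(2) $\Rightarrow$ (1) is trivial. (1) $\Rightarrow$ (3) follows from Remark~\ref{vertex-free} and Proposition~\ref{failure}. For (3) $\Rightarrow$ (2), let $M_0$ have cardinality $\lambda$. If $M_0$ has no vertex, then $P^{M_0}$ is a member of $\cA$ of cardinality $\lambda$, and hence is embeddable. So Proposition~\ref{success} applies in every case.
\end{proof}

\section{Amalgamation above a measurable cardinal}

In this section $\K$ is an arbitrary AEC. We need two standard facts. The first is \L o\'s's theorem for AECs \cite[Section~4]{Bo}.

\begin{fact}\label{los}
Let $\mu>\LS(\K)$ be measurable, and let $U$ be a $\mu$-complete ultrafilter on a set $I$. Then $U$-ultraproducts of members of $\K$ are in $\K$, $U$-ultraproducts of $\K$-embeddings are $\K$-embeddings, and for $M\in\K$ the diagonal map $M\to M^I/U$ is a $\K$-embedding.
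\end{fact}

The second holds because an AEC is determined by its members of size at most $\LS(\K)$ and the ordering on them; see \cite[Chapter~II, \S1]{Sh}.

\begin{fact}\label{setmany}
Up to renaming the symbols, there is only a set of AECs with L\"owenheim--Skolem number at most $\kappa$.
\end{fact}

The next lemma is a routine use of iterated ultrapowers. They were applied to amalgamation, under a categoricity assumption, by Kolman and Shelah \cite{KS}.

\begin{lemma}\label{stretch}
Suppose that $\LS(\K)\le\kappa$ and $\m(\kappa)\le\lambda\le\lambda'$. For every problem $(f_\ell:M_0\to M_\ell)$ of size $\lambda$, there are a problem $(f'_\ell:M'_0\to M'_\ell)$ of size $\lambda'$ and $\K$-embeddings $j_i:M_i\to M'_i$, $i=0,1,2$, such that $j_\ell f_\ell=f'_\ell j_0$ for $\ell=1,2$.

In particular, every member of $\K$ of cardinality $\lambda$ has an extension of cardinality $\lambda'$.
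\end{lemma}

\begin{proof}
Let $\mu=\m(\kappa)$, and let $U$ be a non-principal $\mu$-complete ultrafilter on $\mu$. We define problems $(M_0^\alpha\to M_\ell^\alpha)$ for $\alpha\le\lambda'$, with commuting $\K$-embeddings from earlier to later ones. Start with the given problem. At a successor stage, take the $U$-ultrapower of the whole diagram, with the diagonal maps; this is allowed by Fact~\ref{los}. At a limit stage, take direct limits, using the chain axioms.

An injective function $\mu\to M_0^\alpha$ is not equal to a constant modulo $U$. So the base gains a new element at every successor stage, and $|M_0^{\lambda'}|\ge\lambda'$. Choose $M_0'\preceq M_0^{\lambda'}$ of cardinality $\lambda'$ containing the image of $M_0$. Then choose $M'_\ell\preceq M_\ell^{\lambda'}$ of cardinality $\lambda'$ containing the images of $M'_0$ and $M_\ell$. By coherence, the induced maps are $\K$-embeddings.

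For the last statement, take $f_1$ and $f_2$ to be the identity.
\end{proof}

\begin{proposition}\label{exists}
Suppose that there is a measurable cardinal above $\kappa$.
\begin{enumerate}
\item If $\LS(\K)\le\kappa$ and $\K$ fails amalgamation in some $\lambda\ge\m(\kappa)$, then it fails amalgamation in every $\lambda'\ge\lambda$.
\item Every sufficiently large cardinal is a Hanf bound for $\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Apply Lemma~\ref{stretch} to a problem with no solution. If $(g_1,g_2)$ solved the new problem, then $(g_1j_1,g_2j_2)$ would solve the old one.

(2) Consider the classes $\K$ with $\LS(\K)\le\kappa$ that fail amalgamation in some cardinal $\ge\m(\kappa)$, and let $\lambda_\K$ be the least such cardinal. By Fact~\ref{setmany} and Replacement, the cardinals $\lambda_\K$ are bounded. Let $\mu\ge\m(\kappa)$ be any upper bound. By (1), each of these classes fails amalgamation in $\mu$. So a class with $\LS(\K)\le\kappa$ that has amalgamation in $\mu$ has it in every cardinal $\ge\m(\kappa)$.
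\end{proof}

For comparison, we recall the bound of Baldwin and Boney \cite{BB}. Their hypothesis concerns the cardinals below $\mu$, so we include the short ultraproduct argument for the version we need.

\begin{fact}\label{compact}
A strongly compact cardinal $\mu>\kappa$ is a Hanf bound for $\kappa$.
\end{fact}

\begin{proof}
Suppose that $\LS(\K)\le\kappa$ and $\K$ has amalgamation in $\mu$, and let $M_0\preceq M_1,M_2$ have cardinality $\lambda\ge\mu$. Let $U$ be a fine $\mu$-complete ultrafilter on the set of subsets of $M_1\cup M_2$ of size less than $\mu$. For each such subset $x$, choose $M_i^x\preceq M_i$ of cardinality $\mu$ containing $x\cap M_i$, with $M_0^x\subseteq M_1^x\cap M_2^x$, and solve the resulting problem.

By fineness there are natural maps $M_i\to\prod_x M_i^x/U$. They are $\K$-embeddings by coherence, since their composites with the maps into the ultrapowers of the $M_i$ are diagonal. Composing them with the ultraproduct of the solutions solves the original problem.
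\end{proof}

\section{Amalgamation below the first measurable cardinal}

We now choose the embedding pair. By a \emph{second-order sentence} we mean a sentence in the language of equality with quantifiers over elements and over binary relations. Subsets are coded by their diagonals, and on an infinite set relations of higher arity can be coded using a pairing function. We write $\theta\models\chi$ if a set of cardinality $\theta$ satisfies $\chi$.

\begin{theorem}\label{spectrum}
Let $\kappa$ be an infinite cardinal and $\chi$ a second-order sentence. There is a $\kappa$-axiomatizable universal class $\K_\chi$, with $\LS(\K_\chi)=\kappa$, joint embedding, and no maximal models, such that the infinite cardinals in which $\K_\chi$ fails amalgamation are exactly those in
$$
F_\chi=\{2^\theta\mid \kappa\le\theta<\m(\kappa)\text{ and }\theta\models\chi\}.
$$
In every other infinite cardinal, $\K_\chi$ has disjoint amalgamation.
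\end{theorem}

\begin{proof}
The plan is to let $\cA$ consist of Henkin models of $\chi$, and to let a member of $\cB$ exhibit a relation that is missing from the model.

Let $\tau_0$ consist of unary predicates $X$, $Y$, $C$, and $C_i$ for $i<\kappa$, and a ternary predicate $\varepsilon$. We say that $y\in Y$ \emph{codes} the relation $\{(x,x')\mid\varepsilon(x,x',y)\}$. Let $\Sigma_0$ be the first-order theory saying that:
\begin{enumerate}
\item $X$ and $Y$ partition the universe, and $\varepsilon\subseteq X\times X\times Y$;
\item distinct elements of $Y$ code distinct relations;
\item $C\subseteq X$, and the $C_i$ are distinct one-element subsets $\{c_i\}$ of $C$;
\item $\chi$ holds when its element variables range over $X$ and its relation variables range over the coded relations.
\end{enumerate}
Form $\tau$ by adding a Skolem function for each $\tau_0$-formula, using a dummy argument to avoid constants. A non-empty substructure of a model of $\Sigma_0$ and the Skolem axioms is $\tau_0$-elementary in it, and so is again a model. By the \L o\'s--Tarski theorem, this theory has a universal axiomatization. Let $\cA$ be the class defined by these universal axioms together with
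$$
\forall x\,\Bigl(C(x)\to\bigvee_{i<\kappa}C_i(x)\Bigr).
$$

Let $\tau'$ add a binary predicate $Z$ and unary functions $d_1,d_2$. Let $\cB$ be the class of $\tau'$-structures whose $\tau$-reduct is in $\cA$ and in which, for all $y\in Y$, the elements $d_1(y)$ and $d_2(y)$ are in $X$ and
$$
Z(d_1(y),d_2(y))\iff\lnot\varepsilon(d_1(y),d_2(y),y).
$$
Both classes are $\kappa$-axiomatizable. We put $\K_\chi=\K(\cA,\cB)$.

Call a non-empty $A\in\cA$ \emph{full} if every binary relation on $X^A$ is coded. A non-empty member of $\cA$ expands to a member of $\cB$ exactly when it is not full. So it is embeddable exactly when it has an extension in $\cA$, possibly itself, that is not full. Also, there is a full $A$ with $|X^A|=\theta$ if and only if $\theta\ge\kappa$ and $\theta\models\chi$, and such an $A$ has cardinality $2^\theta$.

The first claim is the classical argument deriving a measure from an extension of a power set. It is also the source of the maximal models in \cite{BoSo}.

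\begin{claim}
If $A$ is full and $|X^A|<\m(\kappa)$, then $A$ has no proper extension in $\cA$. Hence $A$ is not embeddable.
\end{claim}

\begin{proof}
Suppose that $A\subsetneq A'\in\cA$. The extension is $\tau_0$-elementary. If $X^{A'}=X^A$, then fullness and (2) give $A'=A$. So there is $z\in X^{A'}\setminus X^A$. For $S\subseteq X^A$, let $y_S\in Y^A$ code $\{(x,x)\mid x\in S\}$, and put
$$
U=\{S\subseteq X^A\mid A'\models\varepsilon(z,z,y_S)\}.
$$
By elementarity, $U$ is a non-principal ultrafilter on $X^A$.

Suppose that $X^A=\bigcup_{i<\kappa}S_i$, and let $y\in Y^A$ code $\{(x,c_i)\mid i<\kappa,\ x\in S_i\}$. The statements
\begin{gather*}
\forall x\in X\ \exists c\in C\ \varepsilon(x,c,y),\\
\forall x\,\bigl(\varepsilon(x,c_i,y)\to\varepsilon(x,x,y_{S_i})\bigr)\qquad(i<\kappa)
\end{gather*}
hold in $A$, and hence in $A'$. Since $C^{A'}=\{c_i\mid i<\kappa\}$, some $S_i$ is in $U$. Thus $U$ is $\kappa^+$-complete. The completeness of such an ultrafilter is a measurable cardinal $\mu$ with $\kappa<\mu\le|X^A|$ (see \cite[\S2]{Ka}), a contradiction.
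\end{proof}

\begin{claim}
If $A$ is full and $|X^A|\ge\m(\kappa)$, then $A$ is embeddable.
\end{claim}

\begin{proof}
By Lemma~\ref{stretch} applied to $\cA$, the structure $A$ has an extension in $\cA$ whose cardinality is a strong limit. A strong limit cardinal is not of the form $2^\theta$, so this extension is not full.
\end{proof}

Therefore the cardinalities of the members of $\cA$ that are not embeddable are exactly the elements of $F_\chi$. The theorem now follows from Lemma~\ref{universal} and Theorem~\ref{transfer}.
\end{proof}

\begin{theorem}\label{main}
For every infinite cardinal $\kappa$, the following are equivalent:
\begin{enumerate}
\item the Hanf number $H(\kappa)$ exists;
\item there is $\mu\ge\kappa$ such that every $\kappa$-axiomatizable universal class with joint embedding, no maximal models, and amalgamation in $\mu$ has amalgamation in every $\lambda\ge\mu$;
\item there is a measurable cardinal greater than $\kappa$.
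\end{enumerate}
Moreover, any $\mu$ as in (2) is at least $\m(\kappa)$. In particular, $H(\kappa)\ge\m(\kappa)$.
\end{theorem}

\begin{proof}
(3) $\Rightarrow$ (1) is Proposition~\ref{exists}, and (1) $\Rightarrow$ (2) is trivial. For the remaining statements, it is enough to show that no $\mu$ with $\kappa\le\mu<\m(\kappa)$ is as in (2).

Let $\chi_1$ say that the cardinality of the universe is an infinite strong limit. This is second-order: the universe is infinite, and for every subset $S$ of smaller cardinality there are a subset $S'$ of smaller cardinality and a relation $R$ such that every subset of $S$ has the form $\{x\mid R(x,x')\}$ with $x'\in S'$. Let $\chi_2$ say that there are a subset $S$ satisfying $\chi_1$ and a relation $R$ such that $x'\mapsto\{x\in S\mid R(x,x')\}$ is a bijection from the universe onto the power set of $S$.

The elements of $F_{\chi_1}$ have the form $\beth_{\delta+1}$ and those of $F_{\chi_2}$ have the form $\beth_{\delta+2}$, where $\delta$ is zero or a limit ordinal. So $F_{\chi_1}$ and $F_{\chi_2}$ are disjoint. Both are unbounded below $\m(\kappa)$, since $\m(\kappa)$ is either inaccessible or $\infty$. Given $\mu$ with $\kappa\le\mu<\m(\kappa)$, choose $\ell$ with $\mu\notin F_{\chi_\ell}$. By Theorem~\ref{spectrum}, the class $\K_{\chi_\ell}$ has amalgamation in $\mu$ and fails it in some larger cardinal.
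\end{proof}

\begin{corollary}
Grossberg's conjecture holds if and only if there is a proper class of measurable cardinals. If $V=L$, it fails already for sentences of $L_{\omega_1,\omega}$.
\end{corollary}

\begin{proof}
This follows from Theorem~\ref{main} and Scott's theorem that there are no measurable cardinals if $V=L$.
\end{proof}

\begin{remark}
Theorem~\ref{main} also holds for disjoint amalgamation. The classes $\K_\chi$ have the same spectrum for the two properties. In Lemma~\ref{stretch}, an element of $M_\ell$ outside the image of the base stays outside it at every stage. So a disjoint solution of the new problem gives a disjoint solution of the old one, and the proof of Proposition~\ref{exists} goes through.
\end{remark}

\section{Examples}

In this section we take $\kappa=\aleph_0$. The first two examples are special cases of Theorem~\ref{spectrum}, so each is axiomatized by a sentence of $L_{\omega_1,\omega}$. The third concerns the exact value of the Hanf number.

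\subsection{Amalgamation can hold in exactly the limit cardinals}

Let $\chi$ be a valid sentence. Then $\K_\chi$ fails amalgamation in the cardinals $2^\theta$ with $\aleph_0\le\theta<\m(\aleph_0)$, and in no other infinite cardinal. So amalgamation both holds and fails cofinally often below $\m(\aleph_0)$, and it holds from $\m(\aleph_0)$ on. This is the behavior found for joint embedding in \cite{BoSo}, but it occurs here in a class where joint embedding always holds.

If $V=L$, then the generalized continuum hypothesis holds and $\m(\aleph_0)=\infty$. In that case $\K_\chi$ has amalgamation in $\aleph_\alpha$ if and only if $\alpha$ is zero or a limit ordinal.

\subsection{Amalgamation can fail in exactly one cardinal}

Let $\chi$ say that some binary relation makes the universe isomorphic to $(V_{\omega_1},\in)$. The only cardinal satisfying $\chi$ is $\beth_{\omega_1}$. So, provably in ZFC, the class $\K_\chi$ has disjoint amalgamation in every infinite cardinal except $\beth_{\omega_1+1}$, where it fails amalgamation.

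In the same way, we can place the only failure at $2^\theta$ for any infinite $\theta<\m(\aleph_0)$ that is characterized by a second-order sentence. Examples are $\beth_{(2^{\aleph_0})^+}$ and, if they exist, the first inaccessible and the first weakly compact cardinal. Thus even amalgamation in \emph{all} infinite cardinals up to one of these bounds does not transfer upward.

\subsection{The Hanf number may exceed the first measurable cardinal}

Let $h$ be the Hanf number of $L_{\omega_1,\omega_1}$, that is, the least cardinal such that every sentence of this logic with a model of cardinality at least $h$ has arbitrarily large models.

\begin{proposition}\label{omega1omega1}
If $H(\aleph_0)$ exists, then $H(\aleph_0)\ge h$.
\end{proposition}

\begin{proof}
Let $\aleph_0\le\mu<h$, and choose a sentence $\phi$ of $L_{\omega_1,\omega_1}$ that has a model of cardinality at least $\mu$ but does not have arbitrarily large models. We show that $\mu$ is not a Hanf bound.

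Adding countably many Skolem functions of arity at most $\omega$, we replace $\phi$ by a sentence $\phi^*=\forall\bar x\,\psi(\bar x)$, with $\bar x$ countable and $\psi$ quantifier-free, that has models in the same cardinalities. In the new vocabulary there are $2^{\aleph_0}$ quantifier-free formulas in the variables $z_0,z_1,\dots$. List them as $(\eta_r\mid r\subseteq\omega)$.

Let $\tau$ consist of a unary predicate $D$ and unary functions $\pi_n$ for $n<\omega$, and let $\cA$ be the class of all $\tau$-structures. An element $a$ of such a structure determines a sequence $\bar\pi(a)=(\pi_n(a))_{n<\omega}$ and a set $r(a)=\{n\mid D(\pi_n(a))\}$. Let $\tau'$ add a binary predicate $R$. Call a $\tau'$-structure \emph{standard} if its universe is a subset of some $N\models\phi^*$ and, for all its elements $a$ and $b$,
$$
R(a,b)\iff N\models\eta_{r(a)}(\bar\pi(b)).
$$
Substructures and isomorphic copies of standard structures are standard. Let $\cB$ be the universal class of all $\tau'$-structures whose finitely generated substructures are standard. Every member of $\cA$ of cardinality $\mu$ has a standard expansion. So $\K(\cA,\cB)$ has amalgamation in $\mu$, by Theorem~\ref{transfer}.

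Now choose $\lambda>\mu$ such that $\lambda^{\aleph_0}=\lambda$ and $\phi$ has no model of cardinality at least $\lambda$. Take $A\in\cA$ of cardinality $\lambda$ such that $\bar\pi:A\to A^\omega$ is onto and $D$ is neither empty nor all of $A$. Then every subset of $\omega$ has the form $r(a)$, and every countable subset of $A$ lies in a substructure with one generator. By Theorem~\ref{transfer}, it suffices to show that $A$ is not embeddable.

If it is, then $(A,R)\in\cB$ for some $R$. Treating the elements of $A$ as constants, let
$$
\Sigma=\{\eta_{r(a)}(\bar\pi(b))\mid R(a,b)\}\cup\{\lnot\eta_{r(a)}(\bar\pi(b))\mid\lnot R(a,b)\}.
$$
For each quantifier-free sentence with constants from $A$, the set $\Sigma$ contains the sentence or its negation. By the definition of $\cB$, every countable subset of $\Sigma$ holds in some model of $\phi^*$ in which the constants that it mentions are distinct. Hence $\Sigma$ contains $\lnot(a=b)$ for distinct $a,b\in A$, it contains every instance of $\psi$ at closed terms, and it contains every quantifier-free consequence of each of its countable subsets.

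It follows that the equations in $\Sigma$ define a congruence on the closed terms, also for the functions of arity $\omega$. Interpret the relation symbols on the quotient according to $\Sigma$. By induction on formulas, a quantifier-free sentence holds in the quotient if and only if it is in $\Sigma$. So the quotient is a model of $\phi^*$ of cardinality at least $\lambda$, a contradiction.
\end{proof}

\begin{corollary}
If a strongly compact cardinal is consistent with ZFC, then ZFC together with the existence of a measurable cardinal does not decide whether $H(\aleph_0)$ is the first measurable cardinal.
\end{corollary}

\begin{proof}
Magidor \cite{Ma} showed that, relative to a strongly compact cardinal, it is consistent that the first measurable cardinal is strongly compact. In that case $H(\aleph_0)=\m(\aleph_0)$, by Theorem~\ref{main} and Fact~\ref{compact}. Kunen \cite{Ku} showed that, relative to a measurable cardinal, it is consistent that there is a measurable cardinal smaller than $h$. In that case $H(\aleph_0)$ exists by Theorem~\ref{main}, and $H(\aleph_0)>\m(\aleph_0)$ by Proposition~\ref{omega1omega1}.
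\end{proof}

\end{document}
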